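\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ab}[1]{{\mathbf{#1}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\mathbb{V}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Fk}{\operatorname{Fk}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\ltlex}{<_{\mathrm{lex}}}
\newcommand{\lea}{\le_{\mathrm{E}}}
\newcommand{\tv}[1]{[\![\,#1\,]\!]}

\title[Congruence modular subvarieties]{Congruence modular subvarieties of finitely generated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every congruence modular subvariety of an arbitrary finitely generated variety is finitely generated, and that these subvarieties form neither infinite ascending chains nor infinite antichains. Modularity is the exact boundary: every locally finite variety that is not congruence modular has a finite member which, expanded by one idempotent operation, generates a variety with infinite ascending chains and infinite antichains of subvarieties. Our method also shows that there is no infinite antichain of Mal'cev clones on a finite set.
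\end{abstract}

\maketitle

\section{Introduction}

The identities that hold in an algebra $\ab{A}$ define a class of algebras $\Var(\ab{A})$, the \emph{variety generated by} $\ab{A}$. Varieties that arise in this way from a finite algebra are called \emph{finitely generated}. Imposing further identities may destroy this property. Examples of this were found among groupoids by Oates MacDonald and Vaughan-Lee \cite{OV} and among semigroups by Lee \cite{Le}. On the other hand, finite generation passes to subvarieties for groups \cite{OP}, for rings \cite{Kr,Lv}, and, by J\'onsson's Lemma \cite[Corollary~IV.6.10]{BS}, for congruence distributive varieties.

Aichinger and Mayr \cite{AM} proved that it also passes to the subvarieties of $\Var(\ab{A})$ if the finite algebra $\ab{A}$ has an edge term. For $k\ge 2$, a \emph{$k$-edge operation} \cite{BIM} is a $(k+1)$-ary operation that returns $x$ on the tuples $(y,y,x,\dots,x)$ and $(y,x,y,x,\dots,x)$, and on each tuple $(x,\dots,x,y,x,\dots,x)$ with $y$ in one of the places $4,\dots,k+1$. Up to the order of the arguments, the $2$-edge operations are the \emph{Mal'cev operations}, which are defined by $d(x,y,y)=d(y,y,x)=x$.

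All varieties covered by these positive results are \emph{congruence modular}, that is, the congruence lattices of their members are modular. Our first theorem covers every congruence modular variety. Moreover, it puts the hypothesis on the subvariety alone.

\begin{thm}\label{thm:fg}
Let $\ab{A}$ be any finite algebra. Then every congruence modular subvariety of $\Var(\ab{A})$ is finitely generated.
\end{thm}

Here and below, the number of operation symbols may be infinite. In \cite{AM}, finite generation is derived from the ascending chain condition for subvarieties. We obtain a stronger condition, whose part on antichains goes beyond \cite{AM} even if $\ab{A}$ has a Mal'cev term.

\begin{thm}\label{thm:wpo}
Let $\ab{A}$ be any finite algebra, and let $W_1,W_2,\dots$ be congruence modular subvarieties of $\Var(\ab{A})$. Then there are $i<j$ with $W_j\subseteq W_i$. In other words, among the congruence modular subvarieties of $\Var(\ab{A})$ there is no infinite ascending chain and no infinite antichain.
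\end{thm}

\begin{cor}\label{cor:count}
A finitely generated variety has at most countably many congruence modular subvarieties, and every set of them has only finitely many maximal members.
\end{cor}

These results are proved in Section~\ref{sec:var}. By Day's Theorem \cite{Da}, congruence modularity amounts to the existence of certain terms, and so it is inherited by expansions. One may ask whether a weaker condition of this kind would suffice. In Section~\ref{sec:nonmod}, we show that none does.

\begin{thm}\label{thm:char}
For a locally finite variety $V$, the following are equivalent:
\begin{enumerate}
\item $V$ is congruence modular.
\item For every finite algebra $\ab{A}$ with a reduct in $V$, all subvarieties of $\Var(\ab{A})$ are finitely generated.
\item For every such $\ab{A}$, there is no infinite antichain of subvarieties of $\Var(\ab{A})$.
\item For every such $\ab{A}$, there are at most countably many subvarieties of $\Var(\ab{A})$.
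\end{enumerate}
If $V$ is not congruence modular, then \textup{(2)}, \textup{(3)} and \textup{(4)} all fail for an algebra obtained by adding one idempotent operation to a finite member of $V$.
\end{thm}

Congruence $3$-permutable varieties are congruence modular, so Theorems~\ref{thm:fg} and~\ref{thm:wpo} apply to them. Polin's variety is locally finite and not congruence modular. Day and Freese \cite{DF} showed that it is $4$-permutable, and that it satisfies every congruence identity that holds in some nonmodular variety. The last two properties pass to expansions, and hence Theorem~\ref{thm:char} yields:

\begin{cor}
There is a finitely generated congruence $4$-permutable variety that satisfies every congruence identity not implying congruence modularity, and that has a subvariety which is not finitely generated.
\end{cor}

Our method has a consequence for clones as well. Aichinger, Mayr and McKenzie \cite{AMM} proved the descending chain condition for the clones on a finite set that contain a $k$-edge operation, and \cite{AM} extended it to the \emph{clonoids} that we recall in Section~\ref{sec:clonoids}. These results leave open whether infinite antichains exist. In Section~\ref{sec:seq}, we prove that they do not.

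\begin{thm}\label{thm:clones}
Let $T$ be a finite nonempty set, and let $k\ge 2$. Each of the following sets is well partially ordered by inclusion:
\begin{enumerate}
\item the set of clonoids with source $T$ and target $\ab{B}$, where $\ab{B}$ is a fixed finite algebra with a $k$-edge term;
\item the set of clones on $T$ that contain a $k$-edge operation.
\end{enumerate}
In particular, there is no infinite antichain of Mal'cev clones on $T$.
\end{thm}

From \cite{Ai,AMM,AM} we take the encoding of sets of functions by their \emph{forks}, the ordering of words that goes with it, and the representation of an equational theory by pairs of term functions. We add two steps. First, we compare forks inside the minimal sets of tame congruence theory \cite{HM}. This makes an edge term, and indeed any hypothesis on $\ab{A}$, unnecessary. Second, we use the Graham--Rothschild Theorem \cite{GR} to obtain all forks from \emph{finitely many} functions on a larger finite set. The descending chain condition over the larger set then excludes antichains over the original one. Making functions canonical by a Ramsey argument is an idea familiar from the work of Bodirsky and Pinsker \cite{BP}; see also \cite{Ev} for the use of the Ramsey property in the study of permutation modules.

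\section{Preliminaries from universal algebra}

We write $\N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. The first lemma collects all that we need from tame congruence theory. Note that only the quotient is assumed to lie in a congruence modular variety.

\begin{lem}[cf.\ \cite{HM}]\label{lem:tct}
Let $\ab{F}$ be a finite algebra, and let $\psi,\beta$ be congruences of $\ab{F}$ such that $\beta$ covers $\psi$ and $\ab{F}/\psi$ lies in a congruence modular variety. Then $\ab{F}$ has a unary polynomial $e=e\circ e$ whose range $U$ has the following properties:
\begin{enumerate}
\item $\beta\cap U^2\not\subseteq\psi$;
\item $|U|=2$, or some ternary polynomial of $\ab{F}$ restricts to a Mal'cev operation on $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ be a $\langle\psi,\beta\rangle$-minimal set. It satisfies (1) and is the range of an idempotent polynomial \cite[Theorems~2.8 and~2.11]{HM}. Its image in $\ab{F}/\psi$ is a $\langle 0,\beta/\psi\rangle$-minimal set, and the two prime quotients have the same type \cite[Lemma~2.18, Corollary~5.3]{HM}. In a locally finite congruence modular variety, such as $\Var(\ab{F}/\psi)$, only the types $\mathbf{2},\mathbf{3},\mathbf{4}$ occur and all minimal sets have empty tails \cite[Theorem~8.5]{HM}. So each class of $\beta|_U$ contains at least two classes of $\psi|_U$, which means that $U$ equals its body. For the types $\mathbf{3}$ and $\mathbf{4}$, the body has two elements \cite[Lemma~4.17]{HM}. For type $\mathbf{2}$, some polynomial restricts to a Mal'cev operation on the body \cite[Lemma~4.20]{HM}.
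\end{proof}

Let $B$ be a set and $I$ a finite linearly ordered set. A pair $(f,g)\in B^I\times B^I$ \emph{witnesses} the triple $(i,x,y)\in I\times B\times B$ if
\[
f(i)=x,\qquad g(i)=y,\qquad f(j)=g(j)\ \text{ for all } j<i.
\]
For $\theta\subseteq B^I\times B^I$, the triples witnessed by members of $\theta$ are the \emph{forks} of $\theta$. We denote the set of these forks by $\Fk(\theta)$.

\begin{lem}\label{lem:fork}
Let $\ab{B}$ be a finite algebra, let $\ab{F}$ be a subalgebra of $\ab{B}^I$, and let $\theta,\psi$ be congruences of $\ab{F}$ such that $\ab{F}/\psi$ lies in a congruence modular variety. If $\Fk(\theta)=\Fk(\theta\cap\psi)$, then $\theta\subseteq\psi$.
\end{lem}

\begin{proof}
Suppose $\theta\not\subseteq\psi$. Choose a cover $\beta$ of $\psi$ with $\beta\le\theta\vee\psi$, and take $e$ and $U$ from Lemma~\ref{lem:tct}. The entries of a pair in $(\beta\cap U^2)\setminus\psi$ are connected by a chain of $\theta$-steps and $\psi$-steps. Applying $e$ moves this chain into $U$, and so
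\[
R:=(\theta\cap U^2)\setminus\psi
\]
is not empty. Choose $(f,g)\in R$ such that the first place $i$ at which $f$ and $g$ differ is as large as possible. By assumption, some $(f_1,g_1)\in\theta\cap\psi$ witnesses $(i,f(i),g(i))$. Polynomials of $\ab{F}$ act coordinatewise, and $e$ fixes $f$ and $g$. Therefore $(e(f_1),e(g_1))$ witnesses the same triple, and we may assume $f_1,g_1\in U$.

If $|U|=2$, then $f_1\ne g_1$ gives $\{f_1,g_1\}=\{f,g\}$, contradicting $(f,g)\notin\psi$. Hence a polynomial $d$ restricts to a Mal'cev operation on $U$. Let $h:=d(f,f_1,g_1)\in U$. Modulo $\theta\cap\psi$, the element $h$ is congruent to $d(f,f_1,f_1)=f$, and thus $(h,g)\in R$. However,
\begin{align*}
h(j)&=d(f,f_1,f_1)(j)=f(j)=g(j)\quad\text{for } j<i,\\
h(i)&=d(f_1,f_1,g_1)(i)=g_1(i)=g(i).
\end{align*}
This contradicts the choice of $i$.
\end{proof}

The counterpart for edge terms rests on \cite{BIM}. It is needed only for Theorem~\ref{thm:clones}.

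\begin{lem}[{\cite[Lemma~4.1]{AMM}}]\label{lem:edge}
Let $\ab{B}$ be a finite algebra with a $k$-edge term, and let $F\subseteq G$ be subuniverses of $\ab{B}^I$ with $\Fk(F\times F)=\Fk(G\times G)$. If $F$ and $G$ have the same projection to every set of fewer than $k$ coordinates, then $F=G$.
\end{lem}

\section{Preliminaries from order theory and Ramsey theory}

A partially ordered set is \emph{well partially ordered} if every infinite sequence $x_1,x_2,\dots$ in it has members $x_i\le x_j$ with $i<j$. Equivalently, it has neither infinite descending chains nor infinite antichains. This property is preserved by finite products. In a well partially ordered set, every subset has finitely many minimal elements, and the downward closed subsets satisfy the descending chain condition.

Let $T$ be a linearly ordered set with $t\in\N$ elements. We regard a word $a\in T^n$ as a map $[n]\to T$, order $T^n$ lexicographically, and put $T^+:=\bigcup_{n\in\N}T^n$. Deleting from $a$ all but the first occurrence of each letter gives a repetition-free word $\red(a)$.

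A surjection $\tau\colon[n]\to[m]$ is \emph{rigid} if $\min\tau^{-1}(1)<\dots<\min\tau^{-1}(m)$. In this case, $j<\min\tau^{-1}(i)$ implies $\tau(j)<i$. Hence for all $a,c\in T^m$,
\begin{equation}\label{eq:rigid}
\red(a\circ\tau)=\red(a),\qquad\text{and}\qquad c\ltlex a\ \Rightarrow\ c\circ\tau\ltlex a\circ\tau .
\end{equation}
Rigid surjections are closed under composition. For a repetition-free word $w$, the words $a$ with $\red(a)=w$ are exactly the words $w\circ\sigma$ with $\sigma$ a rigid surjection.

If $\red(a)=e_1\cdots e_r$, then cutting $a$ at the first occurrences of its letters gives its \emph{standard form} $a=e_1v_1\cdots e_rv_r$, where $v_i$ is a possibly empty word over $\{e_1,\dots,e_i\}$. We write $a\lea b$ if $b$ has the standard form $e_1w_1\cdots e_rw_r$ and each $v_i$ is a subsequence of $w_i$. This is the order used in \cite{AMM,AM}.

\begin{lem}[{cf.\ \cite[Lemmas~3.2 and~3.4]{AMM}}]\label{lem:higman}
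The set $T^+$ is well partially ordered by $\lea$. If $a\lea b$, then $b=a\circ\tau$ for a rigid surjection $\tau$.
\end{lem}

\begin{proof}
By Higman's Theorem \cite{Hi}, the words over a finite alphabet are well partially ordered by the subsequence relation. The order $\lea$ is a finite disjoint union of finite products of such orders.

If $a\lea b$, then $a=b\circ h$ for a strictly increasing map $h$ that takes first occurrences to first occurrences. Put $\tau(h(i)):=i$. For $j$ outside the range of $h$, let $\tau(j)$ be the place of the first occurrence of $b(j)$ in $a$; then $h(\tau(j))<j$. Thus $b=a\circ\tau$, and $\min\tau^{-1}(i)=h(i)$ for all $i$.
\end{proof}

A \emph{pattern} $p$ consists of words $p_1,\dots,p_k$ over $T$, where $k\in\N$, and of a set $J\subseteq[k]$, such that $p_i$ has length $t$ for $i\in J$ and length $1$ for $i\notin J$. For $n\in\N$, we let $p(n)$ be the word obtained from $p_1\cdots p_k$ by writing each $p_i$ with $i\in J$ exactly $n$ times. The next lemma adapts Jullien's description of the downward closed sets in the subsequence order \cite{Ju}.

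\begin{lem}\label{lem:pattern}
For every downward closed subset $D$ of $\langle T^+,\lea\rangle$, there is a finite set $\mathcal{P}$ of patterns such that
\[
D=\{a\in T^+ \mid a\lea p(n)\text{ for some }p\in\mathcal{P},\ n\in\N\}.
\]
\end{lem}

\begin{proof}
Let $m\ge2$ bound the lengths of the minimal elements of $T^+\setminus D$. Call a nonempty word $v$ \emph{rich} if it is a concatenation of $m$ words, each of which contains all letters of $v$.

We first show by induction on $s$ that a word $v$ with at most $s$ different letters is a concatenation of at most $(2m)^s$ factors, each of which is rich or a single letter. This is clear for the empty word. If $v$ is nonempty, we repeatedly cut off a shortest prefix containing all letters of $v$. If this can be done $m$ times, then $v$ is rich. Otherwise $v=u_1x_1\cdots u_lx_lu_{l+1}$, where $l<m$, the $x_i$ are letters, and each $u_i$ has at most $s-1$ different letters. This gives at most $m(2m)^{s-1}+m\le(2m)^s$ factors.

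Now let $a\in D$ have the standard form $e_1v_1\cdots e_rv_r$. Factoring each $v_i$ in this way, we write $a$ as a concatenation of at most $t(1+(2m)^t)$ factors. We replace each rich factor by a word of length $t$ with the same set of letters, and let $J$ be the set of indices of the rich factors. The result is a pattern $p$. As $a$ ranges over $D$, only finitely many patterns arise; they form $\mathcal{P}$.

The word $p(n)$ has the standard form $e_1w_1\cdots e_rw_r$, where $w_i$ is the part that comes from $v_i$. If $n$ is at least the length of $a$, then $a\lea p(n)$. It remains to prove $p(n)\in D$ for every $n$. A rich word has every word of length at most $m$ in its letters as a subsequence. So each subsequence of $w_i$ of length at most $m$ is a subsequence of $v_i$. Hence every $b\lea p(n)$ of length at most $m$ satisfies $b\lea a$ and lies in $D$. Thus $p(n)$ is above no minimal element of $T^+\setminus D$.
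\end{proof}

\begin{thm}[Graham and Rothschild \cite{GR}]\label{thm:gr}
For all $r,n\in\N$ and every finite set $Y$, there is $N\ge n$ with the following property. For every map $\chi$ from the set of rigid surjections $[N]\to[r]$ to $Y$, there is a rigid surjection $\tau\colon[N]\to[n]$ such that $\chi(\sigma\circ\tau)$ is the same for all rigid surjections $\sigma\colon[n]\to[r]$.
\end{thm}

We use this theorem in the following product form.

\begin{lem}\label{lem:ramsey}
Let $S,Y$ be finite nonempty sets, let $k\ge0$, and let $n\in\N$. Then there is $N\ge n$ such that for every $\chi\colon(S^N)^k\to Y$, there are rigid surjections $\tau_1,\dots,\tau_k\colon[N]\to[n]$ for which
\[
\chi(c_1\circ\tau_1,\dots,c_k\circ\tau_k)\qquad(c_1,\dots,c_k\in S^n)
\]
depends only on $(\red(c_1),\dots,\red(c_k))$.
\end{lem}

\begin{proof}
Composing with a fixed rigid surjection shows that if $N$ has this property, then so does every larger number. The case $k=0$ is trivial.

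For $k=1$, let $w_1,\dots,w_s$ be the nonempty repetition-free words over $S$. Put $n_0:=n$, and let $n_j$ be the number that Theorem~\ref{thm:gr} gives for the length of $w_j$, for $n_{j-1}$, and for $Y$. Let $N:=n_s$ and $\chi_s:=\chi$. For $j=s,\dots,1$, apply Theorem~\ref{thm:gr} to $\sigma\mapsto\chi_j(w_j\circ\sigma)$ to obtain $\rho_j\colon[n_j]\to[n_{j-1}]$, and put $\chi_{j-1}(c):=\chi_j(c\circ\rho_j)$. Then $\chi_{j-1}$ is constant on the words $c$ with $\red(c)=w_j$, and by \eqref{eq:rigid} the later steps preserve this. So $\tau_1:=\rho_1\circ\dots\circ\rho_s$ is as required.

For the step from $k$ to $k+1$, let $N_1$ be suitable for $k$ arguments and the set of values $Y^{S^n}$. Let $N\ge N_1$ be suitable for one argument and the set of values $Y^{(S^{N_1})^k}$. Fix a rigid surjection $\rho\colon[N]\to[N_1]$, and consider
\[
\chi(c_1\circ\rho,\dots,c_k\circ\rho,c)\qquad(c_1,\dots,c_k\in S^{N_1},\ c\in S^N).
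\]
Regarding this as a function of $c$ with values in $Y^{(S^{N_1})^k}$, we obtain $\tau_{k+1}$. We then substitute $c=c_{k+1}\circ\tau_{k+1}$ and regard the result as a function of $(c_1,\dots,c_k)$ with values in $Y^{S^n}$. The induction hypothesis gives $\sigma_1,\dots,\sigma_k\colon[N_1]\to[n]$, and we put $\tau_i:=\sigma_i\circ\rho$ for $i\le k$.
\end{proof}

\section{Clonoids and their congruences}\label{sec:clonoids}

We keep the set $T$ with $t$ elements. A \emph{minor} of $f\colon T^n\to Y$ is a function $T^m\to Y$, $c\mapsto f(c\circ\tau)$, where $\tau\colon[n]\to[m]$ is any map. A set $M\subseteq\bigcup_{n\in\N}Y^{T^n}$ is \emph{minor closed} if it contains all minors of its members. We call $T$ its \emph{source} and $Y$ its \emph{target}, and we write $M^{[n]}$ for its $n$-ary part. Functions into $B\times B$ will be identified with pairs of functions into $B$ of equal arity.

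\begin{de}
Let $\ab{B}$ be an algebra. Following \cite{AM}, a \emph{clonoid} with source $T$ and target $\ab{B}$ is a minor closed set $C$ such that each $C^{[n]}$ is a subuniverse of $\ab{B}^{T^n}$.

A \emph{congruence} of a nonempty clonoid $C$ is a minor closed set $\Theta$ with target $B\times B$ such that each $\Theta^{[n]}$ is a congruence of the algebra $C^{[n]}$. We call $\Theta$ \emph{modular} if some congruence modular variety contains all quotients $C^{[n]}/\Theta^{[n]}$.
\end{de}

Let $B$ be finite. For a minor closed set $M$ with target $B\times B$ and for $x,y\in B$, we put
\[
\Fk(M):=\bigcup_{n\in\N}\Fk(M^{[n]}),\qquad D_{x,y}(M):=\{a\in T^+\mid(a,x,y)\in\Fk(M)\},
\]
where the forks refer to the lexicographic order on $T^n$.

\begin{lem}[{cf.\ \cite[Lemma~4.3]{AM}}]\label{lem:down}
If $\tau$ is a rigid surjection and a function $h$ into $B\times B$ witnesses $(a\circ\tau,x,y)$, then its minor $c\mapsto h(c\circ\tau)$ witnesses $(a,x,y)$. Consequently, $D_{x,y}(M)$ is downward closed with respect to $\lea$.
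\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:rigid}, and the second then follows from Lemma~\ref{lem:higman}.
\end{proof}

We now enlarge the source. Let $S:=T^t$, and let $T'$ be the finite set of nonempty repetition-free words over the alphabet $S$, with any linear order. For $w\in T'$, let $\iota(w)\in T$ be the first entry of the first letter of $w$. Concatenation identifies $(S^n)^k$ with $T^{tnk}$. So every $H\colon(T')^k\to Y$ yields, for each $n\in\N$, a $tnk$-ary function on $T$, namely
\[
H_n(c_1,\dots,c_k):=H(\red(c_1),\dots,\red(c_k))\qquad(c_1,\dots,c_k\in S^n).
\]
Here $\red$ is applied to words over $S$.

\begin{de}
For a minor closed set $M$ with source $T$ and target $Y$, the \emph{derived set} $M'$ consists of all functions $H\colon(T')^k\to Y$, $k\in\N$, such that $H_n\in M$ for every $n\in\N$.
\end{de}

\begin{lem}\label{lem:derived}
Let $M$ be a minor closed set and $C$ a clonoid, both with source $T$.
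\begin{enumerate}
\item $M'$ is minor closed.
\item A function $f\colon T^k\to Y$ lies in $M$ if and only if the function $\hat f$ defined by $\hat f(w_1,\dots,w_k):=f(\iota(w_1),\dots,\iota(w_k))$ lies in $M'$.
\item $C'$ is a clonoid with source $T'$ and the same target as $C$.
\item If $\Theta$ is a modular congruence of $C$, then $\Theta'$ is a modular congruence of $C'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $G$ is a minor of $H$, then $G_n$ is a minor of $H_n$.

(2) The function $\hat f_n$ arises from $f$ by adding inessential variables. Hence each of these two functions is a minor of the other.

(3) The map $H\mapsto H_n$ is a homomorphism from $\ab{B}^{(T')^k}$ to $\ab{B}^{T^{tnk}}$. So $(C')^{[k]}$ is an intersection of preimages of subuniverses.

(4) By (2), $C'$ is nonempty. The relation $(\Theta')^{[k]}$ is the kernel of the homomorphism
\[
(C')^{[k]}\to\prod_{n\in\N}C^{[tnk]}/\Theta^{[tnk]},\qquad H\mapsto\bigl(H_n/\Theta^{[tnk]}\bigr)_{n\in\N}.
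\]
Thus it is a congruence, and its quotient lies in every variety that contains all the factors of this product.
\end{proof}

A clonoid need not be finitely generated, even if its target has a Mal'cev term. The following proposition is our substitute for finite generation.

\begin{pro}\label{pro:finite}
Let $B$ be a finite set, and let $M$ be a minor closed set with source $T$ and target $B\times B$. Then there is a finite set $\mathcal{G}\subseteq M'$ such that
\[
\Fk(M)=\Fk(M\cap L)
\]
for every minor closed set $L$ with the same source and target that satisfies $\mathcal{G}\subseteq L'$.
\end{pro}

\begin{proof}
For all $x,y\in B$, Lemmas~\ref{lem:down} and~\ref{lem:pattern} give a finite set $\mathcal{P}_{x,y}$ of patterns that describes $D_{x,y}(M)$. For each $p\in\mathcal{P}_{x,y}$, we will construct $H\in M'$ such that
\begin{equation}\label{eq:goal}
\text{for every $n\in\N$, some minor of $H_n$ witnesses $(p(n),x,y)$.}
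\end{equation}
Let $\mathcal{G}$ consist of these finitely many functions. If $\mathcal{G}\subseteq L'$, then the witnesses in \eqref{eq:goal} lie in $M\cap L$. So the downward closed set $D_{x,y}(M\cap L)$ contains all $p(n)$ with $p\in\mathcal{P}_{x,y}$, and therefore it equals $D_{x,y}(M)$, as required.

Fix $x,y$ and a pattern $p\in\mathcal{P}_{x,y}$, given by $p_1,\dots,p_k$ and $J$. Let $\Omega_n$ be the set of tuples $(c_1,\dots,c_k)$ with $c_i\in S^n$ for $i\in J$ and $c_i\in T$ for $i\notin J$. Define $\Omega$ in the same way with $T'$ in place of $S^n$, and let $r_n\colon\Omega_n\to\Omega$ apply $\red$ to the components indexed by $J$. Concatenation identifies $\Omega_n$ with the set of words over $T$ of the same length as $p(n)$. For $i\in J$, the $i$-th component of $p(n)$ is the constant word $(p_i,\dots,p_i)\in S^n$.

Given $N\ge n$ and rigid surjections $\tau_i\colon[N]\to[n]$ for $i\in J$, let $\tau^*\colon\Omega_n\to\Omega_N$ replace $c_i$ by $c_i\circ\tau_i$ for each $i\in J$. On words over $T$, this map has the form $c\mapsto c\circ\tau$, where $\tau$ sends the $i$-th block of places onto the $i$-th block. Within a block with $i\in J$, it is given by
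\[
t(l-1)+s\ \mapsto\ t(\tau_i(l)-1)+s\qquad(l\in[N],\ s\in[t]).
\]
Hence $\tau$ is a rigid surjection. We also have $\tau^*(p(n))=p(N)$ and $r_N\circ\tau^*=r_n$. By Lemma~\ref{lem:down},
\begin{equation}\label{eq:pull}
\begin{gathered}
\text{if $h\in M$ witnesses $(p(N),x,y)$,}\\
\text{then $h\circ\tau^*$ lies in $M$ and witnesses $(p(n),x,y)$.}
\end{gathered}
\end{equation}

Let $\mathcal{K}_n$ be the finite set of those $K\colon\Omega\to B\times B$ for which $K\circ r_n$ lies in $M$ and witnesses $(p(n),x,y)$. By \eqref{eq:pull}, we have $\mathcal{K}_1\supseteq\mathcal{K}_2\supseteq\cdots$.

To see that $\mathcal{K}_n\neq\emptyset$, take $N$ from Lemma~\ref{lem:ramsey} for $|J|$ arguments and for the set $Y$ of all maps $T^{[k]\setminus J}\to B\times B$. Since $p(N)\in D_{x,y}(M)$, some $h\in M$ witnesses $(p(N),x,y)$. We regard $h$ as a map from $(S^N)^J$ to $Y$. Lemma~\ref{lem:ramsey} gives rigid surjections $\tau_i$ $(i\in J)$ such that $h\circ\tau^*=K\circ r_n$ for some $K\colon\Omega\to B\times B$. By \eqref{eq:pull}, $K\in\mathcal{K}_n$.

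Hence some $K$ lies in all $\mathcal{K}_n$. Define $H\colon(T')^k\to B\times B$ by first applying $\iota$ to the arguments with index outside $J$, and then applying $K$. Then $H_n$ arises from $K\circ r_n$ by adding inessential variables, so each of these two functions is a minor of the other. This proves $H\in M'$ and \eqref{eq:goal}.
\end{proof}

\section{Chains and antichains of clonoids}\label{sec:seq}

In the next two lemmas, $\ab{B}$ is a finite algebra, and $\mathcal{L}$ is one of the following sets:
\begin{enumerate}
\item[(a)] the set of modular congruences of a fixed nonempty clonoid with finite source and target $\ab{B}$;
\item[(b)] the set of clonoids with a fixed finite source and target $\ab{B}$, where $\ab{B}$ has an edge term.
\end{enumerate}

\begin{lem}\label{lem:dcc}
$\langle\mathcal{L},\subseteq\rangle$ satisfies the descending chain condition.
\end{lem}

\begin{proof}
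Case (b) is \cite[Theorem~5.3]{AM}. In case (a), let $\Theta_1\supseteq\Theta_2\supseteq\cdots$ be a chain in $\mathcal{L}$. For each of the finitely many pairs $(x,y)\in B\times B$, the sets $D_{x,y}(\Theta_j)$ form a descending chain of downward closed subsets of a well partially ordered set. So $\Fk(\Theta_j)=\Fk(\Theta_{j+1})$ for all large $j$. For these $j$ and for all $n$, Lemma~\ref{lem:fork} gives $\Theta_j^{[n]}\subseteq\Theta_{j+1}^{[n]}$.
\end{proof}

\begin{lem}\label{lem:limit}
For every sequence $M_1,M_2,\dots$ in $\mathcal{L}$, there is $i\in\N$ such that each finite subset of $M_i$ is contained in some $M_j$ with $j>i$.
\end{lem}

\begin{proof}
For each $n$, there are only finitely many possibilities for $M_j^{[n]}$. Passing to a diagonal subsequence, we may assume that for each $n$, the sequence $(M_j^{[n]})_{j\in\N}$ is eventually constant.

Let $L_m^{[n]}$ be the join of all $M_j^{[n]}$ with $j\ge m$, formed in the lattice of congruences in case (a), and in the lattice of subuniverses in case (b). Forming a given minor is a homomorphism, and so $L_m:=\bigcup_nL_m^{[n]}$ is minor closed. A congruence that contains a modular congruence is modular. Hence $L_m\in\mathcal{L}$ in both cases.

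By Lemma~\ref{lem:dcc}, there is $i$ with $L_i=L_j$ for all $j\ge i$. For each $n$ and all sufficiently large $j$, we obtain
\[
M_i^{[n]}\subseteq L_i^{[n]}=L_j^{[n]}=M_j^{[n]}.
\]
A finite subset of $M_i$ involves only finitely many arities, and the claim follows.
\end{proof}

\begin{thm}\label{thm:cong}
Let $C$ be a nonempty clonoid with finite source and finite target. Then the modular congruences of $C$ are well partially ordered by inclusion.
\end{thm}

\begin{proof}
Let $\Theta_1,\Theta_2,\dots$ be modular congruences of $C$. By Lemma~\ref{lem:derived}, the derived sets $\Theta_1',\Theta_2',\dots$ are modular congruences of $C'$, and the source of $C'$ is again finite. Take $i$ from Lemma~\ref{lem:limit} for this derived sequence. Let $\mathcal{G}\subseteq\Theta_i'$ be the finite set that Proposition~\ref{pro:finite} gives for $M=\Theta_i$. Then $\mathcal{G}\subseteq\Theta_j'$ for some $j>i$, and hence $\Fk(\Theta_i)=\Fk(\Theta_i\cap\Theta_j)$. Lemma~\ref{lem:fork}, applied in each arity, yields $\Theta_i\subseteq\Theta_j$.
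\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clones}]
(1) For a clonoid $C$, let $C^{2}$ be the minor closed set $\bigcup_nC^{[n]}\times C^{[n]}$. Note that $(C^2)'=(C')^2$. Let $C_1,C_2,\dots$ be clonoids with source $T$ and target $\ab{B}$. Take $i$ from Lemma~\ref{lem:limit} for the sequence $C_1',C_2',\dots$, and take $\mathcal{G}$ from Proposition~\ref{pro:finite} for $M=C_i^2$. There is $j>i$ such that $C_j'$ contains both components of every member of $\mathcal{G}$, as well as $\hat f$ for every $f\in C_i$ of arity at most $t^{k-1}$, where $t=|T|$. For $E:=C_i\cap C_j$, we obtain $\Fk(E^2)=\Fk(C_i^2)$. By Lemma~\ref{lem:derived}(2), $E$ contains all members of $C_i$ of arity at most $t^{k-1}$.

We compare the projections as in \cite[Lemma~5.1]{AM}. Let $f\in C_i^{[n]}$ and $Z\subseteq T^n$ with $|Z|<k$. Call $l,l'\in[n]$ equivalent if $a(l)=a(l')$ for all $a\in Z$. There are $q\le t^{k-1}$ classes. Let $\tau\colon[n]\to[q]$ number the classes, and let $\sigma\colon[q]\to[n]$ choose representatives. The $q$-ary minor $c\mapsto f(c\circ\tau)$ lies in $E$. Hence so does its $n$-ary minor $c\mapsto f(c\circ\sigma\circ\tau)$, which agrees with $f$ on $Z$. Now Lemma~\ref{lem:edge} gives $E^{[n]}=C_i^{[n]}$ for all $n$, and thus $C_i\subseteq C_j$.

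(2) There are finitely many $k$-edge operations on $T$. So every infinite sequence of the clones in question has an infinite subsequence whose members share one such operation $g$. These clones are clonoids with target $\langle T,g\rangle$, and (1) applies.
\end{proof}

\section{Varieties}\label{sec:var}

Let $\ab{A}$ be a finite algebra. Its term functions of positive arity form a clonoid $C$ with source $A$ and target $\ab{A}$, and $C^{[n]}$ is the free algebra of rank $n$ in $\Var(\ab{A})$. As in \cite[Section~6]{AM}, we represent a subvariety $W$ of $\Var(\ab{A})$ by the set $\Th_{\ab{A}}(W)$ with $n$-ary part
\[
\{(s_1^{\ab{A}},s_2^{\ab{A}})\mid s_1,s_2\text{ are $n$-ary terms with }W\models s_1\approx s_2\}.
\]
Since $W$ satisfies all identities of $\ab{A}$, an identity holds in $W$ exactly if the corresponding pair of term functions lies in $\Th_{\ab{A}}(W)$. Hence $\Th_{\ab{A}}(W)$ is a congruence of $C$, and its quotients are the free algebras $\ab{F}_W(n)$. If $W$ is congruence modular, then $\Th_{\ab{A}}(W)$ is therefore a modular congruence.

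\begin{proof}[Proof of Theorem~\ref{thm:wpo}]
By Theorem~\ref{thm:cong}, there are $i<j$ with $\Th_{\ab{A}}(W_i)\subseteq\Th_{\ab{A}}(W_j)$. Then $W_j$ satisfies all identities of $W_i$, and so $W_j\subseteq W_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
Let $W\subseteq\Var(\ab{A})$ be congruence modular. The varieties $\Var(\ab{F}_W(n))$, $n\in\N$, are congruence modular and form an ascending chain with join $W$. By Theorem~\ref{thm:wpo}, this chain is eventually constant. Hence $W$ is generated by one of the finite algebras $\ab{F}_W(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Each congruence modular subvariety of $\Var(\ab{A})$ is generated by a quotient of one of the finite algebras $C^{[n]}$, and there are only countably many such quotients. The maximal members of a set of varieties form an antichain, so the second assertion follows from Theorem~\ref{thm:wpo}.
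\end{proof}

\section{On varieties that are not congruence modular}\label{sec:nonmod}

Let $V$ be a locally finite variety that is not congruence modular. Let $\ab{X}$ be its free algebra on two generators, which we call $0$ and $1$. Let $\ab{P}$ be the subalgebra of $\ab{X}^2$ generated by $\{0,1\}^2$, and let $\beta$ be the congruence of $\ab{P}$ generated by the pair $((0,0),(0,1))$. The following is a standard form of the failure of modularity; compare the pentagons in \cite{Op}.

\begin{lem}\label{lem:day}
$((1,0),(1,1))\notin\beta$.
\end{lem}

\begin{proof}
Let $\ab{F}$ be free in $V$ on $a,b,c,d$. By Day's Theorem \cite{Da}, $V$ is congruence modular if and only if $(a,d)$ lies in the congruence
\[
\delta:=\mathrm{Cg}(b,c)\vee\bigl(\mathrm{Cg}((a,d),(b,c))\wedge\mathrm{Cg}((a,b),(c,d))\bigr)
\]
of $\ab{F}$. Map $\ab{F}$ onto $\ab{P}$ by sending $a,b,c,d$ to $(1,0)$, $(0,0)$, $(0,1)$, $(1,1)$, respectively. The kernel of this homomorphism is the meet that appears in $\delta$. Hence the preimage of $\beta$ is $\delta$, which does not contain $(a,d)$.
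\end{proof}

We write the elements of $X^5$ as $a=(a^{(1)},\dots,a^{(5)})$. For a statement $R$, let $\tv{R}\in X$ be $1$ if $R$ is true, and $0$ otherwise. Define auxiliary binary operations on $X^5$ by
\begin{align*}
f_j(a,b)&:=(0,0,0,\tv{a^{(4)}\ne1\text{ or }b^{(4)}\ne1},j)\qquad(j=0,1),\\
f_2(a,b)&:=(0,0,0,\tv{a^{(2)}=b^{(3)}},0).
\end{align*}
Let $\ab{A}$ be the finite algebra obtained by expanding $\ab{X}^5$ with the idempotent operation
\[
g(a,b,u,v,w):=\begin{cases}
u&\text{if }u^{(1)}=v^{(1)},\ u^{(1)}=w^{(1)},\\
f_0(a,b)&\text{if }u^{(1)}\ne v^{(1)},\ u^{(1)}=w^{(1)},\\
f_1(a,b)&\text{if }u^{(1)}=v^{(1)},\ u^{(1)}\ne w^{(1)},\\
f_2(a,b)&\text{if }u^{(1)}\ne v^{(1)},\ u^{(1)}\ne w^{(1)}.
\end{cases}
\]

\begin{pro}\label{pro:indep}
There are identities $\varepsilon_p$ and finite algebras $\ab{D}_q\in\Var(\ab{A})$, both indexed by the primes, such that $\ab{D}_q\models\varepsilon_p$ if and only if $p\ne q$.
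\end{pro}

\begin{proof}
We first construct the identities. For $x=(x_k)_{k\in\Z_p}\in A^{\Z_p}$, let $R_p(x)$ be the statement
\[
x_k^{(2)}=x_{k+1}^{(3)}\text{ for all }k\in\Z_p,\quad\text{and}\quad x_k^{(2)}\ne x_k^{(3)}\text{ for some }k\in\Z_p.
\]
It is a Boolean combination of the equalities tested by $f_2$. On the two elements $(0,0,0,0,0)$ and $(0,0,0,1,0)$, the operation $f_0$ acts as the Sheffer stroke, which generates all Boolean functions. So some composition $h$ of $f_0$ and $f_2$ satisfies $h(x)=(0,0,0,\tv{\text{not }R_p(x)},0)$ for all $x$. For $j=0,1$, we take the expression $f_j(h(x),h(x))$ and replace the operations $f_0,f_1,f_2$ by
\[
g(\cdot,\cdot,u,v,u),\qquad g(\cdot,\cdot,u,u,v),\qquad g(\cdot,\cdot,u,v,v),
\]
respectively. This yields terms $s_{p,j}$ with
\begin{equation}\label{eq:terms}
s_{p,j}^{\ab{A}}(x,u,v)=\begin{cases}
u&\text{if }u^{(1)}=v^{(1)},\\
(0,0,0,\tv{R_p(x)},j)&\text{otherwise.}
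\end{cases}
\end{equation}
Let $\varepsilon_p$ be the identity $s_{p,0}\approx s_{p,1}$.

Next, we construct the algebras. Let $C_q$ be the set of all $c\colon\Z_q\to A$ such that $c(i)^{(1)}$ and $c(i)^{(5)}$ do not depend on $i$, and
\[
c(i)^{(3)}=c(i+1)^{(2)},\qquad(c(i)^{(4)},c(i)^{(5)})\in P\qquad\text{for all }i\in\Z_q.
\]
This set is closed under the operations of $V$. For $z\in\{0,1\}^{\Z_q}$ and $j\in\{0,1\}$, it contains the element $b_{z,j}\colon i\mapsto(0,0,0,z(i),j)$. If $g$ is applied to members of $C_q$, then the same case of its definition occurs at every $i$. So the result is either the third argument or some $b_{z,j}$. Thus $C_q$ is the universe of a subalgebra $\ab{C}_q$ of $\ab{A}^{\Z_q}$.

For $i\in\Z_q$, let $\gamma_i$ relate $c,d\in C_q$ if $c(l)$ and $d(l)$ agree in their first four components for every $l\in\Z_q$, and
\[
\bigl((c(i)^{(4)},c(i)^{(5)}),\,(d(i)^{(4)},d(i)^{(5)})\bigr)\in\beta.
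\]
This equivalence relation is preserved by the operations of $V$. It is also preserved by $g$, because neither the case distinction nor $f_0,f_1,f_2$ depend on fifth components. Let $\gamma$ be the join of the congruences $\gamma_i$, and let $\ab{D}_q:=\ab{C}_q/\gamma$. We claim that
\begin{equation}\label{eq:gamma}
(b_{z,0},b_{z,1})\in\gamma\quad\Longleftrightarrow\quad z(i)=0\text{ for some }i\in\Z_q.
\end{equation}
If $z(i)=0$, then the pair lies in $\gamma_i$. Suppose that $z$ is constantly $1$, and that $b_{z,0}$ and $b_{z,1}$ are connected by a chain of steps from the relations $\gamma_i$. All fourth components along this chain are $1$. Its fifth components therefore give a chain of $\beta$-steps from $(1,0)$ to $(1,1)$, contrary to Lemma~\ref{lem:day}. This proves \eqref{eq:gamma}.

The set $C_q$ has members with different first components. So by \eqref{eq:terms} and \eqref{eq:gamma}, $\varepsilon_p$ fails in $\ab{D}_q$ if and only if there are $c_k\in C_q$ $(k\in\Z_p)$ such that $R_p((c_k(i))_{k\in\Z_p})$ holds for every $i\in\Z_q$. Put $w(i,k):=c_k(i)^{(2)}$, so that $c_k(i)^{(3)}=w(i+1,k)$. Every map $w\colon\Z_q\times\Z_p\to X$ arises in this way, and the condition becomes
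\begin{gather}
w(i,k)=w(i+1,k+1)\text{ for all }i,k,\label{eq:w1}\\
\text{for each $i$, there is $k$ with }w(i,k)\ne w(i+1,k).\label{eq:w2}
\end{gather}
If $p\ne q$, then $(1,1)$ generates the group $\Z_q\times\Z_p$. In this case \eqref{eq:w1} forces $w$ to be constant, and \eqref{eq:w2} fails. If $p=q$, then $w(i,k):=\tv{i=k}$ satisfies both conditions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Suppose that $V$ is congruence modular and that the finite algebra $\ab{A}$ has a reduct in $V$. Then every member of $\Var(\ab{A})$ has a reduct in $V$, and so $\Var(\ab{A})$ is congruence modular. Now (2), (3) and (4) follow from Theorem~\ref{thm:fg}, Theorem~\ref{thm:wpo} and Corollary~\ref{cor:count}.

Suppose that $V$ is not congruence modular, and let $\ab{A}$ be the algebra constructed above. For a set $Q$ of primes, let $W_Q$ be the variety generated by $\{\ab{D}_q\mid q\in Q\}$. By Proposition~\ref{pro:indep}, $W_Q\models\varepsilon_p$ if and only if $p\notin Q$. Hence $Q\mapsto W_Q$ is an order embedding of the power set of the primes into the lattice of subvarieties of $\Var(\ab{A})$, and (3) and (4) fail.

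Finally, let $Q$ be infinite. Each free algebra $\ab{F}_{W_Q}(n)$ is finite and embeds into a product of algebras $\ab{D}_q$ with $q\in Q$. So it embeds into a finite such product, and it lies in $W_{Q_0}$ for some finite $Q_0\subseteq Q$. Thus every finite member of $W_Q$ lies in a proper subvariety of $W_Q$, and (2) fails.
\end{proof}

\end{document}
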